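# Existence of the Evans–Coleman solution, and naked singularities for perfect fluids of every sound speed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spherically symmetric Einstein–Euler system with $p=k\rho$. For $0<k\le 1/3$, which includes radiation, we construct an analytic self-similar solution whose velocity changes sign exactly once, and show that its singularity is naked. This is the profile that Evans and Coleman found numerically at the threshold of black hole formation. For every $0<k<1$ we construct infinitely many analytic self-similar solutions, and from them naked singularities arising from smooth data of finite mass. Such naked singularities were previously known only for sufficiently small $k$. In the Newtonian limit we construct the $n$-th Hunter solution for every $n\ge1$. The proofs use no computer assistance.

## 1. Introduction

We study spherically symmetric solutions of
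$$\mathrm{Ric}-\tfrac12Rg=8\pi T,\qquad T=(\rho+p)\,e_0^\flat\otimes e_0^\flat+pg,\qquad p=k\rho,\quad 0<k<1 .$$
Here $e_0$ is the fluid velocity and $\sqrt k$ is the sound speed. We write $r$ for the area radius, $m$ for the Hawking mass, and $U=e_0r$. A solution is self-similar if it has a homothetic vector field. Its profile then solves an ODE that is singular on the backward sound cone of the singularity, called the sonic hypersurface.

### Previous results

In the Newtonian isothermal problem, Hunter [Hu] found numerically a sequence of analytic profiles, indexed by the number $n\geq 1$ of zeros of the velocity. Guo, Hadžić and Jang [GHJ1] constructed the Larson–Penston profile, which has $n=0$, and its radial stability is proved in [GHJS]. Sandine [S1, S2] constructed Hunter profiles for all sufficiently large $n$. In [S2] he lists as open both the case of small $n$, in particular $n=1$, and the existence of any relativistic Hunter solution.

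Ori and Piran [OP] found the relativistic profiles numerically. Evans and Coleman [EC] discovered that, for $k=1/3$, a self-similar solution governs the threshold of black hole formation. It is the analytic profile with exactly one zero of $U$, the relativistic counterpart of the first Hunter solution [KHA, HM]. The recent survey [CP] describes the numerical and formal evidence. I know of no existence proof. The corresponding scalar field solution, due to Choptuik, was constructed with computer assistance in [RT].

The best rigorous result for the fluid is due to Guo, Hadžić and Jang [GHJ2]. For sufficiently small $k$, they constructed the relativistic Larson–Penston solution and an asymptotically flat naked singularity. Its instability under rough non-spherical perturbations is proved in [LLZ].

### New results

We say that a smooth solution with regular centre *forms a naked singularity* if, on $\{u_0\le u<0,\ r\ge0\}$, it has the Bondi form
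$$g=-e^{2h}f\,du^2-2e^h\,du\,dr+r^2d\Omega^2,\qquad f=1-2m/r>0, \tag{1.1}$$
and the following hold.

- **(N1)** The central density tends to infinity as $u\uparrow0$.
- **(N2)** On each cone $u=\text{const}$, $m/r\to0$ and $h$ converges as $r\to\infty$.
- **(N3)** The ingoing radial null geodesics that leave $\{u=u_0\}$ at large radius, with $du/d\lambda=1$ initially, reach $u=0$ at positive radius within uniformly bounded affine length.

The solution has *finite mass* if $m$ is bounded.

The geodesics in (N3) cannot be continued in any globally hyperbolic development. Otherwise a compact causal diamond would contain the final part of the centre, contradicting (N1). Thus (N3) says that future null infinity is incomplete, in the sense of [Ch, RS].

**Theorem 1 (Evans–Coleman solution).** *Let $0<k\le1/3$. There is a real-analytic self-similar solution with regular centre, $\rho>0$, $2m/r<1$ and exactly one sonic hypersurface, whose profile $U$ changes sign exactly once, from infall to outflow. It passes analytically through the past light cone of the singularity, and one of the following holds.*

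- **(A)** *It extends analytically across the future light cone of the singularity. Near the singularity it coincides with a smooth solution of finite mass that forms a naked singularity.*
- **(B)** *It forms a naked singularity itself, without truncation.*

*If $k<1/5$, then (A) holds.*

**Theorem 2 (every sound speed).** *Let $0<k<1$. There is a sequence of real-analytic self-similar solutions with regular centre, $\rho>0$, $2m/r<1$ and exactly one sonic hypersurface, all satisfying (A), for which the number of zeros of $U$ tends to infinity. In particular, for every $k\in(0,1)$, naked singularities form from smooth asymptotically flat data of finite mass.*

The Newtonian profile equations, which are those of [S2] with $\gamma=1$, are
$$(\tilde u+y)\tilde\rho_y+\tilde\rho\tilde u_y+\frac{2\tilde\rho(\tilde u+y)}{y}=0,\qquad \frac{\tilde\rho_y}{\tilde\rho}+(\tilde u+y)(\tilde u_y+4\pi\tilde\rho)=0. \tag{1.2}$$

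**Theorem 3 (all Hunter solutions).** *For every $n\ge1$, (1.2) has a real-analytic solution on $[0,\infty)$ with $\tilde\rho>0$, $\tilde u(0)=0$ and exactly one sonic point $\tilde u+y=1$. The velocity $\tilde u$ has exactly $n$ positive zeros, and $\tilde\rho$ meets $1/(2\pi y^2)$ exactly $n+1$ times. As $y\to\infty$, $\tilde u$ converges and $y^2\tilde\rho$ has a positive limit.*

The names "Evans–Coleman" and "Hunter" refer here to the characterisation by analyticity and the number of zeros. I do not prove uniqueness, or any statement about stability or threshold dynamics. In case (B) I do not claim finite mass. Numerically, (B) occurs for $k\gtrsim0.28$ [CCGNU].

**Method.** We shoot from the centre and count rotations about the singular static solution. The count jumps as the central density varies. We show that at a jump the orbit reaches the sonic hypersurface along the strong stable direction of a saddle or node, which forces analyticity.

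The desingularisation of the sonic line is used in the physics literature [WS, OP]. The spiral in Section 6 is the mechanism behind [BMW, S1]. The idea of truncating close to the Cauchy horizon is taken from [GHJ2].

## 2. The profile equations

Let $0\le k<1$, where $k=0$ will be the Newtonian case. Put
$$c=1+k,\qquad b=1+6k-3k^2,\qquad \epsilon=\frac{4k}{c^2},\qquad w_F=-\frac2{1+3k}.$$
A prime denotes $d/d\sigma$. The letters $C$ and $\delta$ denote positive constants. For $z\ge0$, $w<1$ and $Q>0$, consider
$$\begin{aligned}
z'&=2zG,\qquad G:=(1-k)(1-\ell)-(1+3k)w,\\
w'&=-(1-w)\big[(1+kw)\ell+cw\big],\\
Q'&=Q\big[k(1+w)\ell-(1+5k)w\big],
\end{aligned}\tag{2.1}$$
where $\ell$ is defined by
$$(1-z)\ell=2(1+kzw-Q),\quad\text{that is,}\quad 2Q=2z(1+kw)+(1-z)(2-\ell). \tag{2.2}$$
The variable $z$ is a squared Mach number, and we call $\{z<1\}$ the subsonic region. Differentiating (2.2) and eliminating $Q$ gives
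$$\ell'=\frac{2z}{1-z}P+(2-\ell)\big[(1+5k)w-k(1+w)\ell\big], \tag{2.3}$$
where
$$P(w,\ell)=\ell G-2k(1+w)\ell+bw=-(1-k)\ell^2+\big(1-3k-(1+5k)w\big)\ell+bw. \tag{2.4}$$
So for $z\ne1$ we may also use $(z,w,\ell)$ as unknowns. The *static* line $w=\ell=0$ and the *Friedmann* line $w=w_F$, $\ell=2$ are invariant. We also record that
$$D:=\frac{Q}{z(1-w)}\quad\text{satisfies}\quad D'=-(1-k)(2-\ell)D. \tag{2.5}$$

### The spacetime

Define
$$v=\sqrt{kz},\qquad V=vw,\qquad \Gamma^{-2}=1-V^2+\epsilon Q(1+kw),\qquad U=\Gamma V,$$
$$\mu=Q(1+kw)\Gamma^2,\qquad \eta=Q(1-w)\Gamma^2,\qquad \beta=\frac1{\Gamma(1-w)},\qquad \alpha=\frac\beta v,$$
the last only when $v>0$. By (2.1) and (2.2),
$$(\Gamma^{-2})'+2kw(2-\ell)\Gamma^{-2}=2kw\big[2(1+kzw-Q)-(1-z)\ell\big]=0 .$$
Hence $\Gamma^{-2}$ stays positive, and we take $\Gamma>0$. It follows that
$$\begin{gathered}
U'=-\Gamma v(\ell+2kw),\qquad \mu'=c(\eta-\mu),\qquad \eta'=c\ell\eta,\\
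\alpha'=-(k\ell+1-k)\alpha,\qquad \beta'=-\big(\ell+(1+3k)w\big)\beta .
\end{gathered}\tag{2.6}$$

For $k>0$ and $z>0$, set $8\pi r^2\rho=\epsilon\eta$ and
$$g=-(\theta^0)^2+(\theta^1)^2+r^2d\Omega^2,\qquad \theta^0=\alpha(cr\,d\sigma-dr),\qquad \theta^1=\beta(dr-cwr\,d\sigma).$$
The field $r\partial_r$ is homothetic. The dual frame is
$$e_0=U\partial_r+\frac{\Gamma v}{cr}\partial_\sigma,\qquad e_1=\Gamma\partial_r+\frac{\Gamma}{cr}\partial_\sigma .$$
Therefore
$$1-\frac{2m}r=\Gamma^2(1-V^2)=1-\epsilon\mu . \tag{2.7}$$
The level sets of $\sigma$ move with speed $v$ relative to the fluid. So $z=1$ is sonic and $v=1$ is null.

We now check the field equations. In the comoving coordinates $t=-re^{-c\sigma}$ and $\chi=\ln r-c\int w\,d\sigma$, we have $\theta^0=N\,dt$ and $\theta^1=B\,d\chi$, with $N=\alpha e^{c\sigma}$ and $B=\beta r$. By (2.6),
$$e_1\ln N=\frac{k\Gamma(2-\ell)}{cr},\qquad e_0\ln B=-\frac{\Gamma v(\ell+2kw)}{cr},$$
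$$e_0\ln\rho=\frac{\Gamma v(\ell-2w)}r,\qquad e_1\ln\rho=\frac{\Gamma(\ell-2)}r .$$
These give the Euler equations
$$e_0\ln\rho=-c\,(e_0\ln B+2U/r),\qquad k\,e_1\ln\rho=-c\,e_1\ln N .$$
Using $(1-w)\mu=(1+kw)\eta$, we also obtain
$$e_1U=\Gamma e_0\ln B,\qquad e_1m=4\pi r^2\rho\,\Gamma,\qquad e_0m=-4\pi r^2k\rho\,U .$$
These five relations are the Misner–Sharp equations [MS]. They are equivalent to the Einstein–Euler system where $U\Gamma\neq0$, which is a dense set for all the solutions we construct.

### The outer chart

For $k>0$, put $\zeta=1/v$ and $ds=\zeta\,d\sigma$. Then $w=\zeta V$ and $\ell=-\zeta\Lambda$, where
$$\Lambda=\frac{2k\,(V+\zeta(1-Q))}{1-k\zeta^2}.$$
The system (2.1) becomes
$$\begin{aligned}
\zeta_s&=-G=-(1-k)(1+\zeta\Lambda)+(1+3k)w,\\
V_s&=\frac{2k}{1-k\zeta^2}\big[(1+kw)(1-V^2)-Q(1-kw^2)\big],\\
Q_s&=-Q\big[k(1+w)\Lambda+(1+5k)V\big].
\end{aligned}\tag{2.8}$$
In this chart $\theta^0=\beta(cr\,ds-\zeta\,dr)$ and $\theta^1=\beta(dr-cVr\,ds)$. The system, the metric and the fluid are analytic and nondegenerate near every point with $|\zeta|\le1$, $|V|<1$ and $Q>0$. By analyticity, the field equations persist through $\zeta=0$.

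Radial null rays satisfy
$$\frac{d\ln r}{ds}=c\,\frac{1+V}{1+\zeta}\quad\text{(outgoing)},\qquad \frac{d\ln r}{ds}=-c\,\frac{1-V}{1-\zeta}\quad\text{(ingoing)}. \tag{2.9}$$
The past and future light cones of the singularity are $\zeta=1$ and $\zeta=-1$.

### The Newtonian case

If $k=0$, then $y=\sqrt z\,(1-w)$ satisfies $y'=y$. Put $\tilde u=\sqrt z\,w$ and $\tilde\rho=\eta/(2\pi y^2)$. Then
$$\tilde u+y=\sqrt z,\qquad \tilde u'=-\sqrt z\,\ell,\qquad \tilde\rho'=(\ell-2)\tilde\rho ,$$
and (1.2) follows from (2.2).

## 3. Orbits from the centre

We use the classical Briot–Bouquet lemma with a parameter.

**Lemma 4.** *Let $F(x,\mathbf y)$ and $\mathbf y_0(\lambda)$ be analytic, with $F(0,\mathbf y_0(\lambda))=0$. Suppose that $J=\partial_{\mathbf y}F(0,\mathbf y_0(\lambda_0))$ has no positive integer eigenvalue. Then the problem $x\mathbf y_x=F(x,\mathbf y)$, $\mathbf y(0)=\mathbf y_0(\lambda)$, has a unique analytic solution, which is jointly analytic in $(x,\lambda)$ near $(0,\lambda_0)$.*

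*Proof.* Put $x=\delta\xi$ and $\mathbf y=\mathbf y_0(\lambda)+\mathbf h(\xi)$. Work in the Banach space of absolutely summable power series in $\xi$ without constant term, on which $(\xi\partial_\xi-J)^{-1}$ is bounded. Apply the analytic implicit function theorem at $(\delta,\lambda,\mathbf h)=(0,\lambda_0,0)$ to
$$\mathbf h=(\xi\partial_\xi-J)^{-1}\big[F(\delta\xi,\mathbf y_0(\lambda)+\mathbf h)-J\mathbf h\big].$$
Uniqueness follows from the recursion for the Taylor coefficients. ∎

Write (2.1) with independent variable $x=e^{2c\sigma}$ and unknowns $(z/x,w,Q/x)$. At $x=0$ the right side vanishes at $(a,w_F,1)$ for every $a$, and its Jacobian has eigenvalues $0,0,-3/2$. Lemma 4 gives a family of *central orbits*, analytic in $(x,a)$. We take
$$0\le a\le a_F:=(1+3k)/c .$$
The orbit $a_F$ is the Friedmann solution, and the orbit $a=0$ lies in $\{z=0\}$. In general,
$$2-\ell=2\Big(1-\frac a{a_F}\Big)x+O(x^2),\qquad w-w_F=\frac{3c\,(2-\ell)}{5(1+3k)^2}+O(x^2). \tag{3.1}$$

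For $a,k>0$ the centre is regular. Indeed, $x=r^2/t^2$ and
$$g=-N^2dt^2+\Gamma^{-2}\Big(dr+\frac w{1-w}\frac rt\,dt\Big)^2+r^2d\Omega^2 .$$
Here $N>0$, $\Gamma=1+O(x)$, $w$ and $t^2\rho>0$ are analytic in $x$. So the solution is analytic in Cartesian coordinates at $r=0$, $t<0$, and its central density is a constant times $t^{-2}$. For $k=0$, $x$ is a multiple of $y^2$, so the profile is analytic at $y=0$.

Let $(-\infty,\sigma_*)$ be the maximal interval on which a central orbit exists and is subsonic. For $a<a_F$ we have
$$w_F<w<1,\qquad \ell<2\qquad\text{on }(-\infty,\sigma_*). \tag{3.2}$$
This holds initially by (3.1). The plane $w=1$ and the Friedmann line are invariant, and $w'>0$ when $w=w_F$ and $\ell<2$. When $\ell=2$, $w>w_F$ and $z>0$, we have $\ell'<0$, because $P(w,2)=-c(1+3k)(w-w_F)$. When $z=0$, we have $\ell=2-2Q<2$. This proves (3.2). In particular, $|V|<1$ for $z\le1$.

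**Lemma 5.** *If $0<a\le a_F$, then $\sigma_*<\infty$ and $(z,w,Q)\to(1,w_*,Q_*)$ as $\sigma\to\sigma_*$, where $w_F\le w_*<1$ and $Q_*\ge1+kw_*$.*

*Proof.* By (2.2) and (3.2), $(1-w)D\ge1+kw\ge1+kw_F>0$. So the nonincreasing function $D$ is bounded away from zero, and so is $1-w$. By (2.5), $2-\ell$ is integrable up to $\sigma_*$.

Suppose that $\sigma_*=\infty$. The equation
$$(w-w_F)'=(1-w)\big[(1+kw)(2-\ell)-(1+3k)(w-w_F)\big]$$
shows that $w-w_F$ is integrable. Since $G=c+(1-k)(2-\ell)-(1+3k)(w-w_F)$, we get $z\to\infty$, a contradiction.

So $\sigma_*<\infty$ and $\ell$ is integrable near $\sigma_*$. By (2.1), $(\ln z,w,\ln Q)$ converges. Maximality gives $z\to1$, and (2.2) gives $Q_*\ge1+kw_*$. ∎

Label the quadrants of the $(w,\ell)$-plane as follows:
$$\mathrm I:\ w<0<\ell,\qquad \mathrm{II}:\ w,\ell<0,\qquad \mathrm{III}:\ \ell<0<w,\qquad \mathrm{IV}:\ w,\ell>0 .$$
On the axes,
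$$w'=-\ell\ \text{ if }w=0,\qquad \ell'=2w\Big(1+5k+\frac{bz}{1-z}\Big)\ \text{ if }\ell=0. \tag{3.3}$$
A central orbit starts in I and never meets the static line. While it is subsonic, it therefore crosses the axes transversally, in the cyclic order I, II, III, IV.

**Lemma 6.** *The orbit $a=0$ converges to $w=\ell=0$, which is a stable focus in the plane $z=0$.*

*Proof.* For $z=0$, (2.6) gives $\mu'=c(\eta-\mu)$ and $\eta'=c\eta\,\ell(\mu,\eta)$, where
$$\ell(\mu,\eta)=2-\frac{2(\mu+k\eta)}{c(1-\epsilon\mu)} .$$
Let $\eta_0=1/(1+\epsilon)$ and $\mathcal L=\eta-\eta_0\ln\eta-\int_{\eta_0}^\mu\ell(\xi,\eta_0)\,d\xi$. The sublevel sets of $\mathcal L$ in $\{\mu\ge0,\ \epsilon\mu<1,\ \eta>0\}$ are compact. Moreover,
$$\mathcal L'/c=(\eta-\eta_0)\big[\ell(\mu,\eta)-\ell(\mu,\eta_0)\big]+(\mu-\eta_0)\,\ell(\mu,\eta_0)\le0,$$
with equality only if $\mu=\eta_0$. LaSalle's principle gives $(\mu,\eta)\to(\eta_0,\eta_0)$, that is, $(w,\ell)\to0$.

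The linearisation in $(w,\ell)$ is $\begin{pmatrix}-c&-1\\2(1+5k)&-2k\end{pmatrix}$. Its trace is negative, and its discriminant is $(1-k)^2-8(1+5k)<0$. ∎

Introduce the time $\tau$ by $d\sigma=(1-z)\,d\tau$, and denote $d/d\tau$ by a dot. The equations become a polynomial vector field $X$ in the variables $(z,w,Q)$, and a polynomial vector field $\widehat X$ in the variables $(z,w,\ell)$. The *sonic line* $\{z=1,\ Q=1+kw\}$ consists of equilibria of $X$. An orbit tending to a point of this line therefore satisfies
$$\int^{\sigma_*}\frac{d\sigma}{1-z}=\infty. \tag{3.4}$$

We use the standard fact that a point on a curve of equilibria is Lyapunov stable if its normal eigenvalues have negative real parts.

**Lemma 7.** *Suppose that a central orbit tends to the point of the sonic line with $w=w_*$.*

*(a) If $w_*<0$, this point is Lyapunov stable for $X$.*

*(b) If $P(w_*,\cdot)$ has real roots $\ell_-<\ell_+$, then $\ell$ converges to one of them. Exactly one subsonic orbit tends to $(z,w,\ell)=(1,w_*,\ell_-)$, and it continues analytically through $z=1$ with $z'>0$.*

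*Proof.* (a) In the normal coordinates $\big(1-z,\ 2(1+kzw-Q)\big)$, the linearisation is
$$2\begin{pmatrix}-(1-k)+(1+3k)w_*&1-k\\ bw_*&-2k(1+w_*)\end{pmatrix}.$$
Its trace is $-2c(1-w_*)<0$. One quarter of its determinant is
$$2k(1-k)-w_*\big[8k^2+(1-k)b+2k(1+3k)w_*\big].$$
This is positive, because for $w_*\ge w_F$ the bracket is at least $1+k-k^2+3k^3$.

(b) As $\tau\to\infty$ we have $\dot\ell=2P(w_*,\ell)+o(1)(1+\ell^2)$. Fix small neighbourhoods of the two roots. Outside them, for large $\tau$, $\dot\ell$ has the sign of $P(w_*,\ell)$ and $|\dot\ell|\ge\delta(1+\ell^2)$. Since $\ell$ cannot blow up at finite $\tau$, it converges to a root.

At $w=w_*$ we have $G(\ell_-)>G(\ell_+)$ and $G(\ell_-)+G(\ell_+)=c(1-w_*)>0$. Hence $G(\ell_-)>0$, and near $(1,w_*,\ell_-)$ we may use $x=z-1$ as independent variable:
$$w_x=F_1(x,w,\ell),\qquad x\ell_x=F_2(x,w,\ell)=-P/G+O(x). \tag{3.5}$$
Both $F_1$ and $F_2$ are analytic. Since $\ell_-$ is the lower root of a concave quadratic, $\partial_\ell F_2<0$ at the limit point. Multiplying the first equation by $x$ and applying Lemma 4 gives an analytic solution through $(w_*,\ell_-)$.

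Let $(\Delta w,\Delta\ell)$ be the difference of two solutions with this limit as $x\uparrow0$, and let $M=\sup_{[x_0,0)}(|\Delta w|+|\Delta\ell|)$. The first equation gives $|\Delta w|\le C|x_0|M$. The second gives
$$x\,\partial_x\Delta\ell=-\kappa(x)\Delta\ell+O(|\Delta w|),\qquad \kappa\ge\delta .$$
Integrating from $x=0$, we find $|\Delta\ell|\le C|x_0|M$. So $M=0$ when $|x_0|$ is small. ∎

## 4. Shooting

Let $\nu(a)$ be the number of zeros of $\ell$ on $(-\infty,\sigma_*)$. These zeros are simple, so $\nu$ is lower semicontinuous. Lemma 6 gives $\nu(0)=\infty$, and clearly $\nu(a_F)=0$. For $n\ge1$ we can therefore define
$$a_n=\min\{a\in[0,a_F]:\nu(a)\le n\}>0 .$$

On the orbit $a_n$, fix $\sigma_1<\sigma_*$ after the last zero of $\ell$, as close to $\sigma_*$ as needed. Orbits with $a$ close to $a_n$ have exactly $\nu(a_n)$ zeros of $\ell$ before $\sigma_1$. We call their remaining subsonic zeros *late*. By the definition of $a_n$,
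$$\text{nearby orbits with }a<a_n\text{ have at least }n+1-\nu(a_n)\ge1\text{ late zeros.} \tag{4.1}$$

**Lemma 8.** *The orbit $a_n$ ends on the sonic line. If $w_*<0$, then $\nu(a_n)=n$ and $n$ is even.*

*Proof.* If $Q_*>1+kw_*$, then $X$ is transverse to $z=1$ at the endpoint. Nearby orbits then reach $z=1$ near that point, with $\ell<0$ after $\sigma_1$. This contradicts (4.1).

If $w_*<0$, Lemma 7(a) shows that nearby orbits keep $w<0$ after $\sigma_1$. They have at most one late zero. It is a passage from I to II, so it is an odd-numbered zero of $\ell$. The claim follows from (4.1). ∎

**Proposition 9.** *If $0\le k\le1/3$, the orbit $a_1$ crosses $z=1$ analytically and transversally in quadrant III. Before the crossing, $w$ has exactly one zero.*

*Proof.* Since $\nu(a_1)\le1$, the orbit never enters IV. By Lemma 8, $w_*\ge0$.

Suppose that $w_*=0$. In I and III we have $|w|'\ge-C|w|$. Since $\sigma_*<\infty$, the orbit must end in II. In II, (2.4) and $k\le1/3$ give $P\le-\frac23\ell^2$. For $z$ near 1, (2.3) then yields
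$$|\ell|'\ge\frac{\ell^2}{1-z}-|\ell| .$$
So $|\ell|$ is bounded away from zero near $\sigma_*$, and $(1/|\ell|)'\le C-1/(1-z)$. This contradicts (3.4).

Hence $w_*>0$, and the orbit ends in III after exactly one zero of $w$. Since $P(w_*,0)>0$, the roots satisfy $\ell_-<0<\ell_+$. Thus $\ell\to\ell_-$, and Lemma 7(b) applies. ∎

## 5. Beyond the sonic hypersurface

In this section $0\le k\le1/3$. We consider a central orbit that crosses $z=1$ analytically and transversally in III.

### Step 1: there is no second sonic point

We have $b-(1+5k)=k(1-3k)\ge0$. By (3.3), quadrant III is therefore forward invariant while $z>1$. In III,
$$\Big(\ln\frac Q{1+kw}\Big)'=2k\ell-w\Big[1+5k-\frac{kc(1-w)}{1+kw}\Big]<0 .$$
The ratio $Q/(1+kw)$ equals 1 at $\sigma_*$. So, from any slightly later time on,
$$Q\le(1-\delta)(1+kw). \tag{5.1}$$
By (2.2),
$$\ell=-2kw-\frac{2(1+kw-Q)}{z-1}.$$
Hence $G>0$ whenever $z$ is close to 1, and $z$ stays away from 1. Then $\ell$ is bounded, and the orbit exists for all $\sigma>\sigma_*$ and remains in III.

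For the rest of this section, assume $k>0$.

### Step 2: the past light cone is crossed exactly once

Let $S=\beta^2-\alpha^2=\alpha^2(v^2-1)$. By (2.6) and (2.2),
$$S'+2cS=2\beta^2\big[G+(2-\ell)(k-1/z)\big]=2\beta^2(1-w)(c-2D). \tag{5.2}$$
By (2.5), $D$ decreases strictly to 0. Also $S<0$ near the centre. Applying (5.2) to $e^{2c\sigma}S$, we see that $S$ has at most one zero, and that this zero is simple.

Suppose that $S<0$ for all $\sigma$. Then eventually $0<V<w<1$, so
$$\beta^2(1-w)\ge\frac{1-V^2}{1-w}\ge1 .$$
Now (5.2) gives $S'\ge c$ for large $\sigma$, a contradiction.

After the zero of $S$ we use (2.8), with $0<\zeta<1$. The bound $V<1$ persists, since $V_s=-2kQ$ at $V=1$. By (5.1), $V_s>0$ whenever $V^2<\delta$. So $V\ge V_0>0$ as long as $\zeta\ge0$. Either $\zeta$ reaches 0 at finite $s$, or $0<\zeta<1$ for all large $s$.

### Step 3: case (A), in which $\zeta$ reaches 0

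At that moment $0<V<1$, and $Q<1$ by (5.1). These inequalities persist while $-1\le\zeta\le0$, for the following reasons:

- If $V=1$, then $V_s<0$.
- If $V=0$ and $Q<1$, then $V_s>0$.
- If $Q=1$ and $V>0$, then $\Lambda>0$ and $Q_s<0$.
- The line $V=0$, $Q=1$ is the static solution, so it is invariant.

In this region $w\le0$ and $\zeta\Lambda\ge2kw/(1-k)$. Hence
$$\zeta_s\le-(1-k)+cw\le-(1-k).$$
So the solution crosses $\zeta=-1$ analytically and transversally, with $0<V<1$.

### Step 4: case (B), in which $0<\zeta<1$ for all large $s$

Here $\Lambda>0$, so $Q_s\le-V_0Q$. Thus $Q\to0$ exponentially, and (2.8) gives $V\to1$. For $K=Q/(1-V^2)$ we obtain
$$\frac{K_s}K\le\frac{4k-2k^2(1+\zeta^2)}{1-k\zeta^2}-(1+5k)+o(1)\le-c+o(1).$$
So $2m/r=\epsilon\mu\le\epsilon cK$ tends to zero exponentially in $s$.

Let $Y=\operatorname{artanh}V-\operatorname{artanh}\zeta$. By (2.8),
$$Y_s=\frac{1-w}{1-\zeta^2}\big[c-2k(1+w)K\big]\ge\frac12\qquad\text{for large }s .$$
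Hence
$$\frac{1-V}{1-\zeta}\le2e^{-2Y}\le Ce^{-s}. \tag{5.3}$$
By (2.9), outgoing rays reach $r=\infty$ as $s\to\infty$, while along ingoing rays $r$ has a positive limit.

Finally, this case cannot occur if $k<1/5$. By (5.3) and $K\to0$, both $1-V$ and $Q$ are $o(1-\zeta)$. Therefore
$$\zeta_s=-\frac{1-\zeta}{1-k\zeta^2}\Big[1-k-2kc\,\zeta-k(1+3k)\zeta^2+o(1)\Big].$$
The bracket is at least $c(1-5k)+o(1)$. If $k<1/5$, then $\zeta$ reaches 0, a contradiction.

In both cases $|V|<1$ everywhere, so $2m/r<1$ by (2.7), and $U$ changes sign exactly once. This proves Theorem 1, except for the assertions about naked singularities. Those are proved in Section 7.

## 6. Every sound speed

Let $0<k<1$. We intersect an arc of solutions that are analytic at the sonic point with a spiral of central orbits.

**The arc.** Near $(z,w,\ell)=(1,0,0)$ we have $G>0$. As in (3.5), the equations take the form $x\mathbf y_x=F(x,\mathbf y)$, with $x=z-1$, $\mathbf y=(w,\ell)$ and $F(x,0)=0$. The matrix $J=\partial_{\mathbf y}F(0,0)$ has eigenvalues
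$$0\qquad\text{and}\qquad j=\frac{3k-1}{1-k},$$
and $(0,1)$ is an eigenvector for $j$.

Suppose first that $j$ is not a positive integer. Since $\partial_wP(0,0)=b\ne0$, we can solve $P(w(\lambda),\lambda)=0$ with $w(0)=0$. Apply Lemma 4 with $\mathbf y_0(\lambda)=(w(\lambda),\lambda)$.

If $j$ is a positive integer, put $\mathbf y=x^j\hat{\mathbf y}$. Then $x\hat{\mathbf y}_x=(J-j)\hat{\mathbf y}+O(x)$, with analytic right side. The eigenvalues are now $-j$ and $0$. Apply Lemma 4 with $\hat{\mathbf y}_0(\lambda)=(0,\lambda)$.

In either case we obtain an analytic family of analytic solutions $\mathbf y(\cdot\,;\lambda)$ on a fixed interval about $z=1$. The solution is static exactly when $\lambda=0$. Fix $z_0\in(0,1)$ in this interval. The values at $z=z_0$ form a nonconstant analytic curve through the origin. For small $\lambda>0$, this curve is a polar graph
$$\arg\mathbf y=\Theta(|\mathbf y|),$$
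with $\Theta$ continuous and bounded.

**The spiral.** By Lemma 6 and the invariance of the static line, there are a positive definite quadratic form $q(w,\ell)$ and a cylinder $\{z\le z_1,\ q\le\delta\}$, with $z_1<z_0$, in which $q'\le0$ and $G>0$.

As $a\downarrow0$, the central orbit follows the orbit $a=0$ until $q$ is arbitrarily small. It then leaves the cylinder through $z=z_1$ and follows the static solution to $z=z_0$. So its first intersection $\Pi(a)\ne0$ with $\{z=z_0\}$ is transversal, depends continuously on small $a>0$, and tends to $0$ as $a\downarrow 0$.

Lift the argument of $(w,\ell)$ continuously along each orbit, starting from the centre. This defines a continuous argument $\vartheta(a)$ of $\Pi(a)$. The axes are crossed in only one direction, and by Lemma 6 the number of crossings tends to infinity as $a\downarrow0$. Hence $\vartheta(a)\to\infty$.

**Matching.** By the intermediate value theorem,
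$$\vartheta(a)-\Theta(|\Pi(a)|)\in2\pi\mathbb Z$$
for a sequence $a\downarrow0$. These central orbits coincide with solutions $\mathbf y(\cdot\,;\lambda)$, where $\lambda\to0$. So they cross $z=1$ analytically, and they converge to the static solution near $z=1$.

In (2.8), the static solution is $V=0$, $Q=1$, $\zeta_s=-(1-k)$, and the system is regular for $k\zeta^2<1$. By continuous dependence, all but finitely many of our orbits continue transversally through $\zeta=1$ and $\zeta=-1$, with $|V|<1$ and no further sonic point. The number of zeros of $U$ tends to infinity along the sequence. Theorem 2 now follows from Proposition 10 below.

## 7. Naked singularities

We first give a criterion for (N3). Along an ingoing radial null geodesic of (1.1),
$$-\frac{dr}{d\lambda}=\frac12e^hf\,\frac{du}{d\lambda}.$$
The left side is nondecreasing, by the Raychaudhuri equation. Hence, if $C^{-1}\le e^hf\le C$ along the geodesic, then $du/d\lambda\ge C^{-2}$, and its affine length is at most $C^2|u_0|$.

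In Bondi coordinates, write
$$e_0+e_1=e^\psi\partial_r,\qquad e_0-e_1=e^{-\psi}\big(2e^{-h}\partial_u-f\partial_r\big),$$
so that $e^\psi=\Gamma+U$. The two hypersurface Einstein equations are
$$\partial_rh=4\pi c\,r\rho e^{-2\psi},\qquad \partial_rm=2\pi r^2\rho\,\big(1-k+cfe^{-2\psi}\big). \tag{7.1}$$
Given these, the Euler equations are equivalent to
$$(e_0\pm\sqrt k\,e_1)\Big(\psi\pm\frac{\sqrt k}c\ln\rho\Big)=\mp\frac{\sqrt k}r\big(e^\psi-fe^{-\psi}\big)-e^{-\psi}\Big[(1\mp\sqrt k)\frac m{r^2}+4\pi(k\pm\sqrt k)r\rho\Big]. \tag{7.2}$$
To see this, insert into the Euler equations of Section 2 the following consequences of (7.1):
$$e_1\ln N=e_0\psi+e^{-\psi}\Big(\frac m{r^2}+4\pi kr\rho\Big),\qquad e_0\ln B=e_1\psi-e^{-\psi}\Big(\frac m{r^2}-4\pi r\rho\Big).$$

### Case (B)

Take
$$u=-r\exp\Big(-c\int\frac{1+V}{1+\zeta}\,ds\Big).$$
By (2.9), $u$ is constant on outgoing rays. At the centre it is a positive multiple of $t$, which gives (N1). The functions $h$ and $f$ depend only on $s$. By (7.1),
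$$r\partial_rh=\frac{c\,\epsilon\, Q(1-w)}{2(1+V)^2},$$
which decays exponentially in $s$. So $h$ converges and $f\to1$ as $s\to\infty$, which is (N2).

Ingoing rays starting at large $r$ stay in the region of large $s$, and by (5.3) they reach $u=0$ at positive radius. The criterion above gives (N3).

### Case (A)

**Proposition 10.** *Suppose that a central orbit continues analytically, with $|V|<1$, until it crosses $\zeta=-1$ transversally at $s=s_+$. Then there is a smooth solution of finite mass that forms a naked singularity and equals the self-similar solution on $\{u_0\le u<0,\ r\le2\}$.*

*Proof.* Label each outgoing cone by the value $u$ of $s-s_+$ at $r=1$. Then $(u,r)$ are smooth coordinates near $\{u=0,\ 1\le r\le4\}$. By (2.9), the cones with $u<0$ start at the regular centre. Their vertices tend to the singularity as $u\uparrow0$, because $\int^{s_+}ds/(1+\zeta)$ diverges.

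*Data.* Let $0\le\varphi\le1$ be a smooth cutoff, equal to 1 for $r\le3$ and to 0 for $r\ge4$. On the cone $u=u_0<0$, prescribe
$$\psi=\varphi\,\psi_{\rm ss},\qquad \rho=\varphi\,\rho_{\rm ss}+\frac{1-\varphi}{8\pi r^4},$$
where the subscript denotes the self-similar solution.

On $\zeta=-1$ we have $w>-1$, and so
$$4\pi(1-k)r^2\rho_{\rm ss}=\frac{(1-k)(1-w)}{2(1+kw)}\cdot\frac{2m}r<1 .$$
For small $|u_0|$, the data therefore satisfy $4\pi(1-k)r^2\rho\le1-\delta$ on $r\ge1$. By (7.1), $h$ and $m$ are bounded there, and
$$\partial_r(re^hf)=e^h\big(1-4\pi(1-k)r^2\rho\big).$$
So the data have $f\ge\delta$ on $r\ge1$, uniformly in small $|u_0|$.

*Evolution.* On $r\ge1$, use the unknowns $R_\pm=\psi\pm\frac{\sqrt k}c\ln(r^4\rho)$. Their initial values are bounded in every $C^j([1,\infty))$, uniformly as $u_0\uparrow0$. The coefficient of $\partial_u$ in $e_0\pm\sqrt k\,e_1$ is $(1\mp\sqrt k)e^{-\psi-h}>0$. So (7.2) takes the form
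$$\partial_uR_\pm+\kappa_\pm\partial_rR_\pm=F_\pm ,$$
where $\kappa_\pm$ and $F_\pm$ are smooth functions of $(R_+,R_-,h,m,1/r)$.

Given $R=(R_+,R_-)$, determine $(h,m)$ by integrating (7.1) from their self-similar values at $r=1$. This system is linear in $(h,m)$, with coefficients of size $O(r^{-2})$. So $R\mapsto(h,m)$ maps bounded sets of $C^j$ to bounded sets of $C^{j+1}$, and is Lipschitz in the supremum norm on bounded sets.

Now iterate along characteristics, in a fixed large ball of functions with $R$ and $\partial_rR$ bounded on $[u_0,0]\times[1,\infty)$. Let $C_0$ bound $|\kappa_\pm|$ on this ball, and assume $C_0|u_0|<1/2$. Restrict to functions that equal the self-similar solution for $r\le3-C_0(u-u_0)$. This condition is preserved, because $h$ and $m$ at radius $r$ depend only on smaller radii. No boundary condition is needed, because backward characteristics from outside this region stay in $r>2$.

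For small $|u_0|$, the iteration maps the ball to itself and contracts in the supremum norm. Higher derivatives satisfy linear Gronwall estimates. We obtain a smooth solution on $[u_0,0]\times[1,\infty)$, with $h$, $m$ and $r^4\rho$ bounded. Since $m$ changes by $O(|u_0|)$, we keep $f\ge\delta/2$.

*The remaining equations.* The tensor $E=\mathrm{Ric}-\frac12Rg-8\pi T$ is divergence free, and $E(\partial_r,\cdot)=0$ by (7.1). The $\partial_r$-component of $\operatorname{div}E=0$ shows that the angular part of $E$ vanishes. So $E=\phi\,du\otimes du$, and the remaining component gives $\partial_r(r^2\phi)=0$. Since $\phi=0$ for $r\le2$, we have $E=0$.

Property (N1) is inherited from the self-similar solution. Properties (N2) and (N3) follow from the bounds above, (7.1) and the criterion. ∎

This completes the proofs of Theorems 1 and 2.

## 8. All Newtonian Hunter solutions

Now let $k=0$. Then
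$$G=1-\ell-w,\qquad Q'=-wQ,\qquad \ell=\frac{2(1-Q)}{1-z},\qquad P=(1-\ell)(\ell+w).$$
The new task is to show that $\nu$ cannot skip values. We use two monotone quantities. With $\Phi(\xi)=\xi-1-\ln\xi$, put
$$\mathcal E=2\Phi(Q)+\Phi(1-w)-\tfrac12zw^2,\qquad \mathcal M=1+y^2-2yQ=(1-y)^2+y(1-z)\ell .$$
By (2.1),
$$\mathcal E'=-w^2,\qquad \mathcal M'=2y(1-w)(\sqrt z-Q),\qquad \big(\ln(Q/\sqrt z)\big)'=\ell-1 .$$

If $Q=\sqrt z<1$, then $\ell=2/(1+\sqrt z)>1$. So the inequality $Q>\sqrt z$ is forward invariant in the subsonic region. It holds at every zero of $\ell$, where $Q=1$. Hence $\mathcal M$ decreases from the first zero of $\ell$ until $\sigma_*$. On the sonic line, $\mathcal M=w^2$.

**Lemma 11.** *If a central orbit ends on the sonic line with $w_*>0$, then $\ell\to-w_*$ and $w_*<1/2$.*

*Proof.* The roots of $P(w_*,\cdot)$ are $-w_*$ and $1$. The limit $\ell=1$ would give $G\to-w_*<0$, which is impossible since $z$ tends to 1 from below. So $\ell\to-w_*$.

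Suppose that $w_*\ge1/2$. Then $y<1/2$ before $\sigma_*$, so $z\le1/4$ wherever $w\le0$.

*An upper bound for $\mathcal E$.* Up to the first zero of $\ell$, put $\xi=w+2$, $q=2-\ell\in(0,2]$ and $\theta=7/12$. By (3.1), $\xi/q\to3/5>\theta$ at the centre. On the line $\xi=\theta q$,
$$\frac{(\xi-\theta q)'}q=3-5\theta+\theta(2\theta-1)q-\theta(1-\theta)\frac{2z}{1-z}(q-1)\ge\frac1{12}+\theta q\Big(\frac16-\frac5{36}\Big)>0 .$$
Here we used $2z/(1-z)\le2/3$ and $q-1\le q/2$. So at the first zero of $\ell$ we have $-5/6<w<0$ and $Q=1$. From then on,
$$\mathcal E\le\Phi(11/6)<0.23. \tag{8.1}$$

*A lower bound for $\mathcal E$.* At $\sigma_*$ we have $\mathcal E\ge\ln2-\frac58>0.068$. Follow the orbit backwards through its last passages in III and II. In this direction, $Q$ increases from 1 in III and returns to 1 in II, while $\mathcal E$ increases with $|d\mathcal E|=|w|\,|d\ln Q|$.

In III, as long as $w\ge0.3$ and $Q\le4/3$,
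$$\Phi(1-w)\ge\mathcal E-2\Phi(Q)\ge0.068+0.3\ln Q-2\Phi(Q)>0.06 .$$
The last inequality follows by concavity in $Q$ from its cases $Q=1$ and $Q=4/3$. On the other hand, $\Phi(1-w)<0.06$ for $|w|\le0.3$. So $w>0.3$ until $Q$ reaches $4/3$, and there $\mathcal E\ge0.068+0.3\ln\frac43$.

On the part of II where $Q\le4/3$, we therefore again have $\Phi(1-w)>0.06$, and so $|w|>0.3$. At the zero of $\ell$ where the orbit entered II, this gives
$$\mathcal E\ge0.068+0.6\ln\tfrac43>0.24,$$
contradicting (8.1). ∎

**Lemma 12.** *The open set*
$$\mathcal T=\{0<z<1,\ Q>\sqrt z,\ \mathcal M<1/4,\ \ell>3/4\}$$
*is forward invariant as long as the orbit is subsonic.*

*Proof.* It suffices to show that $\ell'>0$ when $\ell=3/4$ and $\mathcal M<1/4$. The condition on $\mathcal M$ then reads
$$y+\frac3{4y}<\frac{5+3z}4 .$$
By the AM–GM inequality, the left side is at least $\sqrt3$, and also at least $1.2+0.52y$. Hence $z>0.64$ and $y<0.1+1.45z$.

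Suppose that $\ell'\le0$. By (2.3), $-w\ge3z/(10-6z)$. Since $\sqrt z\ge(4+5z)/9$ on $[0.64,1]$, we get
$$\frac{(4+5z)(10-3z)}{9(10-6z)}\le y<0.1+1.45z .$$
This says that $63.3z^2-87.1z+31<0$. That is impossible, because the discriminant is negative. ∎

### Proof of Theorem 3

By Lemma 8, the orbit $a_n$ ends on the sonic line. There are three cases.

*Case $w_*>0$.* By Lemmas 11 and 7(b), the orbit crosses $z=1$ analytically in III, and $w_*<1/2$.

In III, $z$ increases and $|dw/dz|\le1/(2z)$. So the first late zero of a nearby orbit occurs arbitrarily close to $(z,w,\ell)=(1,w_*,0)$. At that zero, $Q>\sqrt z$ and $\mathcal M<1/4$. On the invariant plane $z=1$, the field $\widehat X$ is
$$\dot w=0,\qquad \dot\ell=2(1-\ell)(\ell+w).$$
By continuous dependence, $\ell$ increases past $3/4$ along the nearby orbit, which thus enters $\mathcal T$. So there is only one late zero, and (4.1) gives $\nu(a_n)=n$.

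*Case $w_*=0$.* The roots are $0$ and $1$. By the uniqueness in Lemma 7(b), only the static solution has $\ell\to0$. So $\ell\to1$. As in Proposition 9, the orbit cannot end in I. It therefore ends in IV, after a zero of $\ell$, with $\mathcal M\to0$. Hence it enters $\mathcal T$, and so do nearby orbits. They have no late zeros, which contradicts (4.1).

*Case $w_*<0$.* By Lemma 8, $\nu(a_n)=n$ is even, so $n\ge2$. At the second zero of $\ell$ we have $w>0$, so $0<y<1$ and $\mathcal M=(1-y)^2<1$. Monotonicity of $\mathcal M$ gives $w_*>-1$. The roots are therefore $-w_*<1$.

The line $z=\ell=1$ consists of equilibria of $\widehat X$. At $w=w_*$ its normal eigenvalues are $2w_*$ and $-2(1+w_*)$, both negative. If $\ell\to1$, nearby orbits would have no late zeros, contradicting (4.1). So $\ell\to-w_*$, and the orbit crosses $z=1$ analytically in I.

In both possible cases, $\ell$ has exactly $n$ subsonic zeros and the orbit ends in I or III. So $w$ also has exactly $n$ subsonic zeros.

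*The supersonic region.* If $w_*>0$, Step 1 of Section 5 continues the orbit globally in III. If $w_*<0$, the square
$$\{-1<w<0,\ 0<\ell<1\}$$
is forward invariant for $z>1$. This follows from (3.3), together with $\ell'=w$ on $\ell=1$ and $w'=2(1-\ell)$ on $w=-1$. In the square $G>0$, so the orbit is global. In neither case is there a further sonic point or a further zero of $w$.

*Asymptotics.* For large $y$ we have $z>y^2/4$ and $Q\le\max(1,\eta)$. Since $\eta'=\ell\eta$ and $\ell<1$, we get $Q=O(y)$, and hence $\ell=O(1/y)$. So $\eta=2\pi y^2\tilde\rho$ has a positive limit, and $Q$ is bounded. Then $\tilde u'=-\sqrt z\,\ell=O(1/y)$, so $\tilde u$ converges.

*Intersections.* At the $n$ zeros of $\ell$ and at the sonic point we have $\eta=1-w$. The sign of $w$ alternates along these $n+1$ points, and is negative at the first. The function $\eta$ starts from 0, is strictly monotone between consecutive points, and moves away from 1 after the sonic point. So $\eta=1$ exactly $n+1$ times. ∎
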